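# Quantum invariants of 3-manifolds and point counts over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** H. Murakami determined the $SO(3)$ invariant of a rational homology sphere at a $p$-th root of unity modulo the prime above $p$. We extend his formula to 3-manifolds with positive first Betti number. We deduce that for every scheme $X$ of finite type over $\mathbb Z$ there is a closed hyperbolic 3-manifold whose normalized invariant is congruent to $\#X(\mathbb F_p)$ for all large $p$.

## 1 Introduction

Witten's Chern–Simons theory [W], in the form constructed by Reshetikhin and Turaev [RT], assigns a number to a closed 3-manifold $M$ and a root of unity. When the order is a prime $p$, the $SO(3)$ version $\tau_p(M)$ is an algebraic integer [M, MR]. Le [L] proved this for all simple Lie algebras. Chen and Le [CL] extended it to manifolds containing ribbon graphs, and so obtained TQFTs that are almost integral in the sense of Gilmer [G].

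Integrality allows one to expand $\tau_p(M)$ in powers of a generator $h$ of the prime above $p$, and to ask how the coefficients vary with $p$. For a rational homology sphere and $p\nmid|H_1(M)|$, Murakami [M] proved
$$|H_1(M)|\,\tau_p(M)\equiv\left(\frac{|H_1(M)|}{p}\right)\pmod h. \tag{1}$$
Ohtsuki [O1] showed that, once the Legendre symbol is removed, each coefficient is the reduction of a single rational number for all large $p$.

Less is known when $b_1(M)>0$. Cochran and Melvin [CM] gave lower bounds for the $h$-adic valuation of $\tau_p(M)$. Gilmer and Masbaum [GM] proved that $\tau_p(M)$ is divisible by $\tau_p(S^1\times S^2)^k$ if $\pi_1(M)$ maps onto a free group of rank $k$. For $b_1=1$, Ohtsuki [O2] found an expansion governed by the zeros of the Alexander polynomial, building on Rozansky's work [R]. This leaves two questions. What does the quotient $\tau_p(M)/\tau_p(S^1\times S^2)^k$ measure modulo $h$? Does every closed 3-manifold have an expansion like Ohtsuki's?

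Theorem 3.1 answers the first question. The quotient is an explicit integral, in characteristic $p$, over the $SL_2$-representations of the free group. In the nondegenerate case the integrand is the $(p-1)/2$-th power of a twisted torsion, and for $k=0$ the formula is (1). Theorem 3.2 shows that these integrals include the point counts modulo $p$ of all schemes of finite type over $\mathbb Z$. The answer to the second question is therefore no: the valuation of $\tau_p(M)$ can jump exactly at the supersingular primes of an elliptic curve (Corollary 4.1). In these results the manifold is fixed and $p$ varies. For the realization of congruence classes at a fixed level, see Detcherry, Godfard and Santharoubane [DGS].

Several tools come from earlier work. The color $z+2$ is the one used in integral TQFT by Gilmer, Masbaum and van Wamelen [GMW]. Gaussian integration against an equivariant linking matrix is modelled on Garoufalidis and Kricker [GK]. Lemma 5.5 uses the trace-absorbing device of Razmyslov and Zubrilin [Z]. Lemma 5.7 combines the Chevalley–Warning argument with standard operations on diagonals [BLS]. We treat only $SO(3)$ and only the reduction modulo $h$. Other Lie algebras and higher coefficients are not addressed.

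Section 2 contains the definitions, Section 3 the main results, and Section 4 the application to elliptic curves. The proofs are in Section 5.

## 2 Preliminaries

Throughout, $p\ge5$ is a prime and
$$d=\frac{p-1}2,\qquad N=\frac{p-3}2 .$$
Manifolds are oriented and connected, and links are framed. We write $[y^j]f$ for the coefficient of $y^j$ in $f$.

### 2.1 The $SO(3)$ invariant

Let $\langle\,\cdot\,\rangle$ be the Kauffman bracket. The empty link has value $1$, the unknot has value $-A^2-A^{-2}$, and a positive curl multiplies the value by $-A^3$. To color a component by $z^j$ is to replace it by $j$ parallel copies, and this extends linearly to polynomials in $z$. Put
$$\omega=\prod_{i=2}^{d}\left(z+A^{2i}+A^{-2i}\right),\qquad \nu=(z+A^2+A^{-2})\,\omega .$$

Let $A$ be a primitive $2p$-th root of unity, $\mathcal O=\mathbb Z_{(p)}[A]$ and $h=1-A^4$. Then $\mathcal O$ is a discrete valuation ring with uniformizer $h$ and residue field $\mathbb F_p$, and $A\equiv-1\pmod h$. We use two facts from [BHMV].

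(i) The bracket of a colored link in $S^3$ vanishes if some component is colored by a multiple of $\nu$.

(ii) The polynomial $\omega$ is a nonzero scalar multiple of the $SO(3)$ Kirby color. Thus, if $M$ is obtained by surgery on $L\subset S^3$, then
$$\tau_p(M)=\frac{\langle L(\omega)\rangle}{G_+^{\,b_+}\,G_-^{\,b_-+b_0}}$$
is an invariant of $M$. Here $L(\omega)$ is $L$ with every component colored by $\omega$, and $G_\pm$ is the bracket of the $\pm1$-framed unknot colored by $\omega$. The integers $b_+,b_-,b_0$ count the positive, negative and zero eigenvalues of the linking matrix.

We have $\tau_p(S^3)=1$, and $\tau_p(S^1\times S^2)$ has valuation $N$. Define
$$\tau_p^{(k)}(M)=\tau_p(M)\big/\tau_p(S^1\times S^2)^k .$$

### 2.2 Links in a handlebody

Let $H\subset S^3$ be the product of a disc with $k$ holes and an interval. The group $F=\pi_1(H)$ is free on the loops $g_1,\dots,g_k$ around the holes. Let $U=U_1\cup\dots\cup U_k\subset S^3\setminus H$ be the $0$-framed unlink in which $U_i$ encircles the $i$-th handle. Surgery on $U$ gives $\#^kS^1\times S^2$, and every link in this manifold can be isotoped into $H$.

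#### 2.2.1 The skein algebra

Let $\mathcal S$ be the Kauffman bracket skein algebra of $H$ over $\mathbb Z[A^{\pm1}]$, with $A$ an indeterminate. It is a free module, and its product is given by stacking. Let $\mathcal S_{\mathcal O}$ be its specialization to $\mathcal O$.

Let $R$ be the $\mathbb Z_{(p)}$-algebra of functions on $\mathrm{Hom}(F,SL_2(\mathbb C))=SL_2(\mathbb C)^k$ generated by the functions $\operatorname{tr}g\colon\rho\mapsto\operatorname{tr}\rho(g)$, for $g\in F$. We write $f(1)$ for the value of $f$ at the trivial representation. Sending a knot in the class $g$ to $-\operatorname{tr}g$ identifies the specialization of $\mathcal S\otimes\mathbb Z_{(p)}$ at $A=-1$ with $R$ [B, PS]. Hence $\mathcal S_{\mathcal O}/h=R/p$. We write $\bar S$ for the image of $S\in\mathcal S_{\mathcal O}$ in $R/p$.

#### 2.2.2 Null-homotopic links

Call a link $L=K_1\cup\dots\cup K_n\subset H$ *null-homotopic* if each component is null-homotopic in $H$. Orient the components and choose lifts $\tilde K_i$ to the universal cover of $H$. The *equivariant linking matrix* $\Lambda$ has entries
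$$\Lambda_{il}=\sum_{g\in F}\operatorname{lk}(\tilde K_i,g\tilde K_l)\,g\in\mathbb Z[F],$$
where the self-linking of $\tilde K_i$ is its framing. The matrix is Hermitian for the involution $\bar g=g^{-1}$. Every Hermitian matrix arises in this way, by adding clasps and curls to an unlink. The augmentation $\Lambda(1)$ is the ordinary linking matrix.

Let $M_L$ be the result of surgery on $L\cup U$. Then $\pi_1(M_L)$ maps onto $F$, and $\Lambda$ presents the first homology of the corresponding cover.

Conversely, every closed $M$ whose fundamental group maps onto $F$ is of the form $M_L$. Indeed, $M$ contains $k$ disjoint surfaces with connected complement [J]. Surgery on push-offs of cut systems of these surfaces compresses them to spheres. Further surgery away from the spheres gives $\#^kS^1\times S^2$. The map to a wedge of circles dual to the surfaces extends over the trace of these surgeries, and on $\#^kS^1\times S^2$ it induces an isomorphism of fundamental groups. So the dual link is null-homotopic.

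#### 2.2.3 Functions attached to $\Lambda$

Let $\operatorname{Ad}\colon SL_2(\mathbb C)\to SO_3(\mathbb C)$ be the adjoint representation in the basis of Pauli matrices $\sigma_1,\sigma_2,\sigma_3$. Applying $\operatorname{Ad}\circ\rho$ to the entries of $\Lambda$ gives a symmetric $3n\times3n$ matrix $\operatorname{Ad}\Lambda$ of functions of $\rho$. Let $s$ be the diagonal matrix with blocks $s_1I_3,\dots,s_nI_3$. Define $D$ and $\Gamma_j$ by
$$D(s)=\det(1-s\operatorname{Ad}\Lambda),\qquad D(s)^{-1/2}=\sum_{j\in\mathbb N^n}\Gamma_j\,s^j .$$

Proposition 5.1 shows that $\Gamma_j\in R$ when every $j_i<p$. Since $D$ has degree at most $3$ in each variable, its coefficients then lie in $R$ too. We write $\Gamma_N$ for $\Gamma_{(N,\dots,N)}$.

If $\det\Lambda(1)\ne0$, let $\mathcal T=\pm\det\operatorname{Ad}\Lambda$, with the sign chosen so that $\mathcal T(1)>0$. This is the order of the first homology of the $F$-cover twisted by the adjoint representation. We call it the *twisted torsion*.

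### 2.3 An integral in characteristic $p$

Let $C$ be the Casimir operator on polynomial functions on $SL_2$. It acts by $c(c+2)$ on the matrix coefficients of the irreducible representation of dimension $c+1$, and it preserves polynomials with integer coefficients. The Haar integral of a polynomial $f$ over $SU(2)$ is the value at $1$ of $\prod_{i\ge2}\big(1-C/(i^2-1)\big)f$. We truncate this product:
$$\Pi=\prod_{i=2}^{d}\Big(1-\frac{C}{i^2-1}\Big).$$
The denominators are prime to $p$. Let $\Pi_i$ denote $\Pi$ acting on the $i$-th factor of $SL_2^k$. For $f\in R$ define
$$\int_p f=(\Pi_1\cdots\Pi_kf)(1)\bmod p\ \in\mathbb F_p .$$

## 3 The main results

**Theorem 3.1** *Let $L\subset H$ be a null-homotopic link with equivariant linking matrix $\Lambda$, and let $M=M_L$.*

*(a) The number $\tau_p^{(k)}(M)$ lies in $\mathcal O$. If $\Lambda(1)$ has $b_+$ positive eigenvalues, then*
$$\tau_p^{(k)}(M)\equiv(-1)^{Nb_+}\int_p\Gamma_N\pmod h .$$

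*(b) Suppose that $p\nmid\det\Lambda(1)$. Equivalently, $b_1(M)=k$ and $H_1(M)$ has no $p$-torsion. Then*
$$|\operatorname{Tors}H_1(M)|\;\tau_p^{(k)}(M)\equiv\int_p\mathcal T^{(p-1)/2}\pmod h .$$

The first assertion in (a) is the theorem of Gilmer and Masbaum [GM]. The congruences are what we add to it.

**Remark 3.1** For $k=0$ we have $\mathcal T=|H_1(M)|^3$, and (b) is Murakami's formula (1). In general $\mathcal T^p$ behaves as a constant under $\int_p$ (Lemma 5.3), so the integrand is a constant multiple of $\mathcal T^{-1/2}$. Thus (b) has the shape of Witten's stationary phase term [W] for the flat connections pulled back from $F$.

**Example 3.2** The Borromean rings present $T^3$ with $k=1$, $n=2$, $\Lambda_{11}=\Lambda_{22}=0$ and $\Lambda_{12}=g_1-1$. With $y=4-(\operatorname{tr}g_1)^2$ we get $D=(1-s_1s_2y)^2$ and $\Gamma_N=y^N$. Lemma 5.4 then gives $\tau_p^{(1)}(T^3)\equiv(-1)^Nd$. Up to the normalizing sign, this is the dimension $d$ of the TQFT space of the torus.

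**Theorem 3.2** *Let $X$ be a scheme of finite type over $\mathbb Z$. There are an integer $k$ and a closed hyperbolic 3-manifold $M$, with $\pi_1(M)$ mapping onto a free group of rank $k$, such that*
$$\frac{\tau_p(M)}{\tau_p(S^1\times S^2)^k}\equiv\#X(\mathbb F_p)\pmod h$$
*for all sufficiently large primes $p$.*

## 4 One application

To rule out an expansion of Ohtsuki's type, we allow a generous class of coefficients. Following Rosen [Ro], call a sequence $c_p\in\mathbb F_p$ *algebraic* if there are a finite Galois extension $K/\mathbb Q$ and a function $\phi\colon\mathrm{Gal}(K/\mathbb Q)\to K$ such that
$$c_p\equiv\phi(\mathrm{Frob}_{\mathfrak p})\pmod{\mathfrak p}$$
for all but finitely many primes $\mathfrak p$ of $K$, where $p$ is the prime below $\mathfrak p$. Rational numbers and Legendre symbols give algebraic sequences. So all the coefficients of $\tau_p$ for a rational homology sphere are algebraic.

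**Corollary 4.1** *Let $E$ be an elliptic curve over $\mathbb Q$, with Frobenius traces $a_p$. There are an integer $k$ and a closed hyperbolic 3-manifold $M$ such that $\tau_p^{(k)}(M)\equiv-a_p\pmod h$ for all large $p$. In particular, for large $p$, the valuation of $\tau_p(M)$ equals $kN$ if $p$ is ordinary for $E$ and exceeds $kN$ if $p$ is supersingular.*

*If $E$ has no complex multiplication, the sequence $\tau_p^{(k)}(M)\bmod h$ is not algebraic, even after its terms are multiplied by arbitrary elements of $\mathbb F_p^\times$.*

**Proof** Apply Theorem 3.2 to an affine Weierstrass model of $E$, which has $p-a_p$ points. By Chebotarev's theorem, the set of primes at which an algebraic sequence vanishes is finite or has positive density. The supersingular primes of a curve without complex multiplication form an infinite set [E] of density zero [S]. ∎

Since $|a_p|\le2\sqrt p$, the invariants of this one manifold determine $a_p$ for all large $p$.

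## 5 Proofs

### 5.1 Proof of Theorem 3.1(a)

We use the following proposition, which is proved in Section 5.4. For $j\in\mathbb N^n$, let $L_j\in\mathcal S$ be obtained from $L$ by coloring $K_i$ with $(z+2)^{j_i}$. Put $|j|=\sum j_i$ and $j!=\prod j_i!$.

**Proposition 5.1** *If $L$ is null-homotopic, then $L_j$ is divisible by $(A+1)^{|j|}$ in $\mathcal S$. The value of $L_j/(1-A^4)^{|j|}$ at $A=-1$ is $j!\,\Gamma_j$.*

The next lemma deals with the surgery on $U$.

**Lemma 5.2** *For $S\in\mathcal S_{\mathcal O}$, the number $I(S)=\langle S\cup U(\omega)\rangle/\langle U(\omega)\rangle$ lies in $\mathcal O$, and $I(S)\equiv\int_p\bar S\pmod h$.*

**Proof** We may assume that $S$ is a link. Suppose it passes $m$ times through the $i$-th handle. The circle $U_i$ acts on these strands by an element $\mu$ of the Temperley–Lieb algebra $TL_m$.

Put $A=-e^\hbar$. Over $\mathbb Q[[\hbar]]$, the algebra $TL_m$ is a product of matrix algebras indexed by the highest weights $c$ occurring in $(\mathbb C^2)^{\otimes m}$. On the factor indexed by $c$, the element $\mu$ is the scalar $-A^{2c+2}-A^{-2c-2}$. Therefore
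$$\mu+A^{2l}+A^{-2l}=4\hbar^2(l^2-1-C)+O(\hbar^3), \tag{2}$$
where $C$ is the Casimir operator of $(\mathbb C^2)^{\otimes m}$. As $TL_m$ is free over $\mathbb Z[A^{\pm1}]$, the left side is divisible by $(A+1)^2$ over that ring. The case $m=0$ computes $\langle U_i(\omega)\rangle$.

Multiply (2) over $l=2,\dots,d$ and specialize $A$. We find that $\omega(\mu)/\langle U_i(\omega)\rangle$ is defined over $\mathcal O$ and is congruent to $\Pi$ modulo $h$. At $A=-1$, inserting $C$ in the $i$-th handle applies the Casimir operator to the $i$-th variable, and the bracket in $S^3$ is evaluation at the trivial representation. The lemma follows. ∎

**Proof of Theorem 3.1(a)** Each $A^{2i}+A^{-2i}-2$ is divisible by $h^2$. Hence
$$\omega=(z+2)^N+\sum_{l<N}\omega_l\,(z+2)^l,\qquad\omega_l\in h^{2(N-l)}\mathcal O .$$
By Proposition 5.1,
$$L(\omega)=h^{nN}S,\qquad\bar S=(N!)^n\,\Gamma_N . \tag{3}$$

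Apply (3) with $k=0$ to the $\pm1$-framed unknot. Since $N\equiv-3/2\pmod p$ and $N<p$,
$$G_\pm/h^N\equiv N!\,[s^N](1\mp s)^{-3/2}\equiv N!\,(\mp1)^N\pmod h .$$
Together with (2), this confirms that $\tau_p(S^1\times S^2)$ has valuation $2N-N=N$.

The linking matrix of $L\cup U$ is $\Lambda(1)\oplus0$. So
$$\tau_p^{(k)}(M)=\frac{I(L(\omega))}{G_+^{\,b_+}G_-^{\,n-b_+}},$$
and (a) follows from (3) and Lemma 5.2. ∎

### 5.2 Proof of Theorem 3.1(b)

Let $\mathcal A$ be the quotient of $R$ by the ideal of all $f$ such that $\int_pff'=0$ for every $f'\in R$. Since $\int_p1=1$, it is a nonzero $\mathbb F_p$-algebra.

**Lemma 5.3** *The following hold in $\mathcal A$.*

*(i) For $g\in F$, $(\operatorname{tr}g-2)^d=0$. Consequently $f^p=f(1)$ for all $f\in R$.*

*(ii) $\Gamma_j=0$ if every $j_i<p$ and some $j_i\ge d$.*

**Proof** Suppose that $S\in\mathcal S_{\mathcal O}$ is a colored link with one color divisible by $\nu$. By fact (i) of Section 2.1, $I(SS')=0$ for all $S'$. If $S=h^eS_0$, then Lemma 5.2 shows that $\bar S_0=0$ in $\mathcal A$.

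For (i), color a knot in the class $g$ by $\nu$, and note that $\nu\equiv(z+2)^d\pmod h$. The elements $\operatorname{tr}g-2$ generate the ideal of functions vanishing at $1$. This gives the assertion about $f^p$.

For (ii), suppose $j_i\ge d$. Color $K_i$ by $(z+2)^{j_i-d}\nu$ and every other $K_l$ by $(z+2)^{j_l}$. As in (3), the result is $h^{|j|}S_0$ with $\bar S_0=j!\,\Gamma_j$, and $j!$ is prime to $p$. ∎

**Proof of Theorem 3.1(b)** We work in $\mathcal A[s_1,\dots,s_n]$. Let $T$ be the sum of the terms $\Gamma_js^j$ with every $j_i\le N$, and let $\theta_i=s_i\,\partial/\partial s_i$.

The series $\Gamma=D^{-1/2}$ satisfies $2D\,\theta_i\Gamma+\Gamma\,\theta_iD=0$. By Lemma 5.3(ii), the polynomial $2D\,\theta_iT+T\,\theta_iD$ therefore contains no monomial in which all exponents are less than $p$. Its degree in each variable is at most $N+3<p$, so it is zero. Hence
$$Q=T^2D$$
satisfies $\theta_iQ=0$ for all $i$. Its degree in each variable is at most $2N+3=p$. So $Q$ is a polynomial in $s_1^p,\dots,s_n^p$ of degree at most one in each.

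We claim that $Q$ has coefficients in $\mathbb F_p$, and we argue by induction on $n$. Setting $s_n=0$ gives the corresponding polynomials for the link without $K_n$, so $Q|_{s_n=0}$ has coefficients in $\mathbb F_p$. Divide the identity $Q=T^2D$ by its value at $s_n=0$. Over the ring $\mathcal B=\mathcal A[[s_1,\dots,s_{n-1}]]$ we obtain
$$1-c\,s_n^p=(1-e_1s_n+e_2s_n^2-e_3s_n^3)\,V(s_n),\qquad\deg V\le p-3,$$
with $c,e_1,e_2,e_3\in\mathcal B$. Thus $x^3-e_1x^2+e_2x-e_3$ divides $x^p-c$, and its companion matrix $Y$ satisfies $Y^p=c$. In characteristic $p$ this gives
$$3c=\operatorname{tr}(Y^p)=(\operatorname{tr}Y)^p=e_1^p .$$
By Lemma 5.3(i), $e_1^p$ has coefficients in $\mathbb F_p$. Since $Q=(1-cs_n^p)\,Q|_{s_n=0}$, the claim follows.

The top coefficient of $Q$ is $\pm\Gamma_N^2\mathcal T$. So $\Gamma_N^2\mathcal T$ is a constant in $\mathcal A$, and by Lemma 5.3(i) the constant is $\Gamma_N(1)^2\mathcal T(1)$.

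Put $o=|\det\Lambda(1)|=|\operatorname{Tors}H_1(M)|$. Then $\mathcal T(1)=o^3$. Writing $s$ also for $\operatorname{diag}(s_1,\dots,s_n)$, we have modulo $p$
$$\Gamma_N(1)=[s_1^N\cdots s_n^N]\det(1-s\Lambda(1))^{-3/2}\equiv[s_1^N\cdots s_n^N]\det(1-s\Lambda(1))^{N}=(-1)^{Nb_+}o^N .$$

Let $u=\Gamma_N/\Gamma_N(1)$ and $v=\mathcal T/\mathcal T(1)$. In $\mathcal A$ we have $u^2v=1$ and $u^p=v^p=1$. Hence
$$u=(u^2)^{(p+1)/2}=v^{-(p+1)/2}=v^{d}.$$
Therefore $(-1)^{Nb_+}\Gamma_N=o^{N-3d}\,\mathcal T^d=o^{-1}\mathcal T^d$ in $\mathcal A$, and (b) follows from (a). ∎

### 5.3 Proof of Theorem 3.2

Put
$$y_i=3-\operatorname{tr}\operatorname{Ad}\rho(g_i)=4-(\operatorname{tr}g_i)^2,\qquad w_i=1-\frac{y_i}4,\qquad\kappa=\frac{(-1)^d}2 .$$

#### 5.3.1 Computing the integral

**Lemma 5.4** *For $f\in\mathbb Z_{(p)}[y_1,\dots,y_k]$,*
$$\int_pf\equiv\kappa^k\,[y_1^N\cdots y_k^N]\;f\prod_iw_i^{-1/2}\pmod p .$$
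*In particular, for an integer $b\ge0$,*
$$\int_pw_i^b\equiv-2\binom{b-1/2}{N}. \tag{4}$$

**Proof** Both sides factor over the variables, so we may take $k=1$ and $f=y^j$. If $j\ge d$, both sides vanish, the left one by Lemma 5.3(i).

Let $j\le N$. Then $y^j$ is an integer combination of irreducible characters of highest weights $c\le p-3$. For $1\le c\le p-3$ we have $c+1\equiv\pm i\pmod p$ for some $i$ with $2\le i\le d$, so $\Pi$ kills that character modulo $p$. Hence $\int_py^j$ is the reduction of the Haar integral, which is $\frac12\binom{2j+2}{j+1}$.

Since $d\equiv-1/2$ and $4^d\equiv1$, the right side is
$$\kappa\binom{-1/2}{N-j}(-4)^{j-N}\equiv\frac12\binom{d}{j+1}(-4)^{j+1}\equiv\frac12\binom{2j+2}{j+1}.$$
Formula (4) follows from $\kappa(-4)^{-N}\equiv-2$. ∎

#### 5.3.2 Realizing a polynomial by a knot

**Lemma 5.5** *For every $f\in\mathbb Z[y_1,\dots,y_{k-1}]$ there is a null-homotopic knot $K\subset H$, independent of $p$, such that $\Lambda(1)=0$ and $\Gamma_N=(8y_kw_kf)^N$.*

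**Proof** For $S\in SO_3$ and a skew-symmetric $3\times3$ matrix $B$,
$$S^{-1}B+BS+SBS^{-1}=(\operatorname{tr}S)\,B .$$
Indeed, write $Bx=u\times x$ and use
$$\det(Sx,u,x')+\det(x,Su,x')+\det(x,u,Sx')=(\operatorname{tr}S)\det(x,u,x').$$
So if $c\in\mathbb Z[F]$ and $\operatorname{Ad}c$ is skew-symmetric, the operation $c\mapsto g^{-1}c+cg+gcg^{-1}$ multiplies $\operatorname{Ad}c$ by $\operatorname{tr}\operatorname{Ad}\rho(g)$.

Start from $\beta=g_k-g_k^{-1}$. Iterating these operations and taking integer combinations, we find $c\in\mathbb Z[F]$ with $\operatorname{Ad}c=f\operatorname{Ad}\beta$. The element $a=c\bar\beta+\beta\bar c$ is Hermitian and has augmentation $0$. Choose $K$ with $\Lambda=(a)$.

We have $\operatorname{Ad}a=-2f(\operatorname{Ad}\beta)^2$. If $\operatorname{Ad}\rho(g_k)$ has eigenvalues $1,t,t^{-1}$, then $-(\operatorname{Ad}\beta)^2$ has the eigenvalue $0$ once and the eigenvalue $-(t-t^{-1})^2=4y_kw_k$ twice. Thus $D(s)^{-1/2}=(1-8y_kw_kf\,s)^{-1}$. ∎

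#### 5.3.3 Diagonals

Call a sequence $(\alpha_n)_{n\ge0}$ a *diagonal* if
$$\alpha_n=[y_1^n\cdots y_m^n]\,P/Q$$
for some $m$ and some $P,Q\in\mathbb Q[y_1,\dots,y_m]$ with $Q(0)=1$. Multiplying by $1/(1-y_{m+1})$ increases $m$ without changing the sequence. In particular, diagonals form a vector space.

**Lemma 5.6** *For every diagonal $(\alpha_n)$ there are an integer $k$ and a null-homotopic knot $K\subset H$ with $\Lambda(1)=0$ such that $\tau_p^{(k)}(M_K)\equiv\alpha_N\pmod h$ for all large $p$.*

**Proof** Lemma 5.5 produces only $N$-th powers. We use two more variables to select a single term of a binomial expansion.

We may assume that $m$ is odd. Let $k=m+3$ and $w=w_1\cdots w_m$, and put
$$f=c_1\,w_{m+1}^2w_{m+2}\;Q^2w\;+\;c_2\,w_{m+1}^4w_{m+2}^2\;PQ^4w^3,\qquad c_1=-2r^2,\quad c_2=\frac{2^{m+5}r^4}{3}.$$
Here $r$ is a positive integer, chosen so that $f$ has integer coefficients. Let $K$ be given by Lemma 5.5. Take $p\ge7$ prime to $r$ and to the denominators of the coefficients of $P$ and $Q$.

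In the binomial expansion of $f^N$, the $j$-th term depends on $y_{m+1}$ and $y_{m+2}$ only through the factor $w_{m+1}^{2N+2j}\,w_{m+2}^{N+j}$. By (4) and $N\equiv-3/2$, the integral of this factor is
$$4\binom{N+2j-2}{N}\binom{j-2}{N}.$$
The first binomial coefficient vanishes for $j=0$, and the second vanishes for $2\le j\le N$. For $j=1$ the product is $4(-1)^N$. So only $j=1$ contributes.

The part of that term involving $y_1,\dots,y_m$ is $(Q^2w)^{N-1}PQ^4w^3$. Modulo $p$ and the $y_i^p$, we have $Q^p\equiv1$ and $w^{p/2}\equiv1$. Hence this part is congruent to $w^{1/2}P/Q$, and by Lemma 5.4 its integral is $\kappa^m\alpha_N$. The same lemma gives $\int_p(8y_kw_k)^N=8^N\kappa$.

Theorem 3.1(a), with $b_+=0$, now yields
$$\tau_p^{(k)}(M_K)\equiv4N\,(-8c_1)^N\,\frac{c_2}{c_1}\,\kappa^{m+1}\,\alpha_N .$$
We have $4N\equiv-6$, $(-8c_1)^N=(4r)^{p-3}\equiv1/(16r^2)$ and $\kappa^{m+1}=2^{-m-1}$. So the factor in front of $\alpha_N$ is $3c_2/(2^{m+5}r^4)=1$. ∎

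#### 5.3.4 Counting points

**Lemma 5.7** *For every scheme $X$ of finite type over $\mathbb Z$ there is a diagonal $(\alpha_n)$ such that $\alpha_N\equiv\#X(\mathbb F_p)\pmod p$ for all large $p$.*

**Proof** The scheme $X$ is a finite disjoint union of locally closed affine subschemes. So we may assume that $X=\{f_1=\dots=f_r=0\}\subset\mathbb A^e$ with $e\ge1$. The indicator function of $X(\mathbb F_p)$ is $\prod_i(1-f_i^{p-1})$. After expanding this product, it suffices to treat the sum of $f^{p-1}$ over $\mathbb F_p^e$ for a single integer polynomial $f$. We have
$$\sum_{x\in\mathbb F_p^e}f(x)^{p-1}\equiv(-1)^e\sum_{1\le m_1,\dots,m_e\le\deg f}\big[x_0^{p-1}x_1^{(p-1)m_1}\cdots x_e^{(p-1)m_e}\big]\frac1{1-x_0f}.$$
The index set does not depend on $p$. Put $m_0=1$. Since $p-1=2(N+1)$, it remains to prove the following: if $\Phi$ is a rational function regular at $0$, then
$$n\mapsto\Big[\prod_ix_i^{2m_i(n+1)}\Big]\Phi$$
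is a diagonal.

Single out one variable $x$ and write $\Phi=\sum_a\Phi_ax^a$. Let $h_a$ be the complete homogeneous symmetric polynomial of degree $a$ in new variables $u_1,\dots,u_l$. Then
$$\tilde\Phi=\sum_a\Phi_ah_a=\sum_{i=1}^l\frac{u_i^{l-1}\Phi(u_i)}{\prod_{j\ne i}(u_i-u_j)} .$$
If $\Phi=P/Q$, then $\tilde\Phi\prod_iQ(u_i)$ is an alternating polynomial divided by the Vandermonde determinant, hence a polynomial. So $\tilde\Phi$ is rational and regular at $0$. The coefficient of $(u_1\cdots u_l)^{n+1}$ in $\tilde\Phi$ is $\Phi_{l(n+1)}$.

Apply this to each $x_i$ with $l=2m_i$. Then lower all exponents from $n+1$ to $n$ by applying $\Psi\mapsto(\Psi-\Psi|_{u=0})/u$ in each new variable $u$. ∎

#### 5.3.5 End of the proof

Lemmas 5.6 and 5.7 give a manifold $M_0=M_K$ that satisfies the congruence of Theorem 3.2. It remains to make it hyperbolic.

A compact orientable 3-manifold is *excellent* if it is Haken, boundary-irreducible, anannular and atoroidal, and is not a ball. We use two results of Myers [My].

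- A nonempty compact proper 1-manifold that meets each boundary sphere in at least two points is homotopic, relative to its boundary, to one with excellent exterior.
- Two excellent manifolds glued along a closed boundary surface of genus at least two form an excellent manifold.

Apply the first result to two trivial arcs in $M_0$ minus a ball. We obtain a genus two handlebody $Y\subset M_0$ with excellent exterior such that $\pi_1(Y)\to\pi_1(M_0)$ is trivial. Apply it again to get a knot $J\subset Y$ that is null-homotopic in $Y$ and has excellent exterior in $Y$. By the second result the exterior of $J$ in $M_0$ is excellent, so its interior is hyperbolic by Thurston's theorem. By hyperbolic Dehn surgery, the manifold $M$ obtained from $M_0$ by $1/r$ surgery on $J$ is hyperbolic for large $r$. Fix such an $r$.

Isotope $Y$ into $H\setminus K$. It lifts homeomorphically to the universal cover of $H$, and $J$ bounds a Seifert surface in $Y$. The $1/r$ surgery is surgery on $r$ parallel copies of $J$, each with framing $+1$ relative to this surface. Hence $M=M_L$ for a null-homotopic link $L$ whose matrix is $\Lambda\oplus I_r$.

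Each new diagonal entry multiplies $\Gamma_N$ by $[s^N](1-s)^{-3/2}\equiv(-1)^N$ and increases $b_+$ by one. By Theorem 3.1(a), $\tau_p^{(k)}(M)\equiv\tau_p^{(k)}(M_0)\pmod h$. This proves Theorem 3.2. ∎

### 5.4 Proof of Proposition 5.1

Put $A=-e^\hbar$ and extend scalars to $\mathbb Q[[\hbar]]$. The module $\mathcal S$ is free and $1-A^4=-4\hbar+O(\hbar^2)$. So it suffices to show that $L_j=O(\hbar^{|j|})$, with leading term $(-4\hbar)^{|j|}j!\,\Gamma_j$. We first treat $j=(1,\dots,1)$.

#### 5.4.1 Expansion in chords

Since $L$ is null-homotopic, crossing changes turn it into an unlink. So we can describe $L$ as follows. Start from a $0$-framed unlink bounding disjoint discs, together with disjoint framed arcs that have their ends on the unlink and are otherwise transverse to the discs. Along each arc, bring the two strands together with parallel orientations and insert a full twist of sign $\epsilon=\pm1$. Finally, add $f_i$ curls to the $i$-th component.

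An arc from the $i$-th to the $l$-th component determines an element $g\in F$. It contributes $\epsilon g$ to $\Lambda_{il}$ and $\epsilon g^{-1}$ to $\Lambda_{li}$. The curls contribute $f_i$ to $\Lambda_{ii}$.

In $TL_2$, the positive full twist has eigenvalue $A^2$ on the Jones–Wenzl idempotent and $A^{-6}$ on the complementary idempotent. So it equals $\exp(2\hbar t)$, where $t$ has eigenvalues $1$ and $-3$.

The closure of $t$ is $A^4+1+A^{-4}-3=O(\hbar^2)$. Subtracting a scalar of order $\hbar^2$ from $t$ therefore gives an element $\mathfrak c$ whose closure vanishes. This element is a unit multiple of the diagram in which the two strands are joined by an edge of color $2$. We call it a *chord*. The algebra $TL_2$ is spanned by $1$ and $\mathfrak c$. At $\hbar=0$, a chord inserts $\sum_a\sigma_a\otimes\sigma_a$ into the product of traces.

Each full twist and each set of curls now has an expansion
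$$1+2\epsilon\hbar\,\mathfrak c+2\hbar^2\mathfrak c^2+\hbar^3\varrho,\qquad\text{respectively}\qquad(-A^3)^{f_i}=1+3f_i\hbar+\hbar^2\varrho', \tag{5}$$
where $\varrho\in TL_2\otimes\mathbb Q[[\hbar]]$ is a combination of $1$ and $\mathfrak c$, and $\varrho'$ is a scalar. Expand $L_j$ by choosing one summand of (5) for every arc and every component. Each term is the unlink with chords running along some of the arcs.

Call a component *untouched* if the summand $1$ is chosen for its curls and for every arc ending on it. Deleting a component from $L$ forces exactly these choices. So the summand $2$ of the color $z+2$ combines with the terms in which the component is untouched.

#### 5.4.2 Counting powers of $\hbar$

In each term, distribute the powers of $\hbar$ displayed in (5) among the components. An arc gives half of its exponent to each of its ends, and each component keeps the exponent coming from its curls. Call the total received by a component its *share*.

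The discs have disjoint ball neighborhoods. The $i$-th ball contains the $i$-th circle, the ends of the chords attached to it, and segments of the chords that cross the disc. This configuration is an element of a free skein module of the ball, and it may be divisible by a further power of $\hbar$.

- If the share is $0$, the component is untouched. Its ball contributes $\mu+2$, which is divisible by $\hbar^2$ by (2) with $l=0$.
- If the share is $1/2$, the circle carries exactly one chord end. At $\hbar=0$ crossings are immaterial and $\operatorname{tr}\sigma_a=0$. So its ball is divisible by $\hbar$.
- If the share is $1$, the circle carries either exactly two chord ends, or the factor $3f_i\hbar$ and no chord end.

Every other share is at least $3/2$. Thus each component accounts for an exponent of at least $1$, with equality possible only in the third case. It follows that $L_j=O(\hbar^n)$. Only terms in which every share is $1$ contribute to the coefficient of $\hbar^n$.

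#### 5.4.3 The leading term

These terms may be evaluated at $\hbar=0$. A chord along an arc with group element $g$ inserts $\sum_{a,b}(\operatorname{Ad}\rho(g))_{ab}\,\sigma_a\otimes\sigma_b$. A circle with two chord ends contributes $-\operatorname{tr}(\sigma_a\sigma_b)=-2\delta_{ab}$. A circle with the factor $3f_i\hbar$ contributes $-6f_i\hbar$.

Introduce variables $\xi_i=(\xi_{i1},\xi_{i2},\xi_{i3})$ and put $|\xi_i|^2=\sum_a\xi_{ia}^2$. The last two contributions are the results of applying $\partial_{ia}\partial_{ib}$ and $f_i\hbar\sum_a\partial_{ia}^2$ to $-|\xi_i|^2$. The coefficients in (5) are those of the exponential series. So the sum of the terms is
$$\mathbb E\Big[\prod_i\big(-|\xi_i|^2\big)\Big],\qquad\text{where}\qquad\mathbb E[\phi]=\exp\Big(\hbar\sum_{i,l,a,b}(\operatorname{Ad}\Lambda_{il})_{ab}\,\partial_{ia}\partial_{lb}\Big)\phi\,\Big|_{\xi=0}.$$

For general $j$, apply this to the link consisting of $j_i$ parallel copies of each $K_i$. The equivariant linking number of a copy of $K_i$ with a copy of $K_l$ is $\Lambda_{il}$, also when $i=l$. So the variables belonging to copies of the same component may be identified. The leading term of $L_j$ is therefore $\mathbb E\big[\prod_i(-|\xi_i|^2)^{j_i}\big]$.

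Finally, $\mathbb E$ is the formal Gaussian expectation with covariance $2\hbar\operatorname{Ad}\Lambda$. Hence
$$\mathbb E\Big[\exp\Big(-\sum_is_i|\xi_i|^2\Big)\Big]=\det(1+4\hbar\,s\operatorname{Ad}\Lambda)^{-1/2}=\sum_j(-4\hbar)^{|j|}\,\Gamma_j\,s^j .$$
Comparing the coefficients of $s^j$ proves Proposition 5.1. ∎
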